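\documentclass[12pt,leqno]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{hyperref}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\T{{\mathbb T}}
\def\OO{{\mathcal O}}
\def\DD{{\mathcal D}}
\def\EE{{\mathcal E}}
\def\mm{{\mathfrak m}}
\def\nn{{\mathfrak n}}
\def\rb{\bar\rho}
\def\ve{\varepsilon}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{df}[theorem]{Definition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\title[Jacobi forms modulo $2$ and Selmer groups]{Jacobi forms modulo $2$ and the order of the $2$-Selmer group}
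\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F50; Secondary 11F33, 11F37, 11F80, 11G05}
\keywords{Jacobi forms, half-integral weight, Hecke algebras, Selmer groups}

\begin{document}

\begin{abstract}
We study the isomorphisms of Kohnen and of Skoruppa--Zagier over the $2$-adic integers. There are three main results.
(i) Let $E$ be an elliptic curve of prime conductor $N$ and negative discriminant, supersingular at $2$, with non-zero $2$-Selmer group. The eigenspace of $E$ in the Jacobi cusp forms modulo $2$ of weight $2$ and index $N$ has dimension $\frac12\#\Sel_2(E)$. The same holds for lattice index.
(ii) For such a curve, the Skoruppa--Zagier isomorphism holds over $\Z_2$ at the maximal ideal of $E$ if and only if the $2$-Selmer rank is one.
(iii) More generally, under explicit conditions, an eigenform modulo $2$ with Selmer rank $s$, whose level is a product of $t$ distinct odd primes, occurs in the plus space of weight $3/2$ with multiplicity exactly $2^{s+t-1}$.
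\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
By a theorem of Skoruppa and Zagier~\cite{SZ}, Jacobi forms of index $m$ carry the same Hecke action as a certain space of elliptic modular forms of level $m$. The corresponding theorem for the plus space is due to Kohnen~\cite{Ko}. The case of lattice index was studied by Ajouz~\cite{Aj}, and Hayashida~\cite{Ha} proved such an isomorphism for the root lattices $D_r$ of odd rank, as conjectured by Mocanu.

These are statements about complex vector spaces. Both sides also contain natural Hecke-stable lattices, namely the forms with integral Fourier coefficients, and one may ask whether these are isomorphic. In integral weight, an eigenform modulo a prime is determined up to a scalar by its eigenvalues. We show that modulo $2$ this fails for Jacobi forms and for the plus space, and that the failure is measured exactly by a Selmer group. Thus the integral Hecke module of Jacobi forms determines the $2$-Selmer rank, however large that rank may be.

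\subsection{Jacobi forms and elliptic curves}
Let $N$ be an odd prime. Let $L$ be a positive-definite even lattice of determinant $2N$ and rank $r\equiv1 \bmod 4$, and put $\epsilon(L):=(-1)^{(r-1)/4}$. These lattices play the role in level $N$ that $D_1$ and $D_5$ play in level $2$. We write
\[
 J_L:=J^{\mathrm{cusp}}_{\frac{r+3}{2},L}
\]
for the space of Jacobi cusp forms of weight $\frac{r+3}{2}$ and index $L$. For $r=1$ this is $J^{\mathrm{cusp}}_{2,N}$. Let $S_2^{\pm}(N)$ be the span of the newforms of weight $2$ on $\Gamma_0(N)$ with root number $\pm1$. It is known (see \S\ref{ss:jacobi}) that
\begin{equation}\label{id:SZ}
 J_L\cong S_2^{-\epsilon(L)}(N),
\end{equation}
where $T^J(p)$ corresponds to $T_p$ for $p\nmid 2N$. Let $J_L(\Z)$ be the lattice of forms with integral Fourier coefficients, and put $J_L(A):=J_L(\Z)\otimes A$. We use similar notation for the other spaces.

\begin{theorem}\label{thm:jacobi}
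Let $E/\Q$ be an elliptic curve of prime conductor $N$ and negative discriminant, with supersingular reduction at $2$. Put
\[
 \mu_L(E):=\dim\{\phi\in J_L(\F_2)\ :\ \phi|T^J(p)=a_p(E)\,\phi\ \text{ for all } p\nmid 2N\}.
\]
If $\Sel_2(E/\Q)\neq0$, then
\[
 \mu_L(E)=\tfrac12\,\#\Sel_2(E/\Q).
\]
If $\Sel_2(E/\Q)=0$, then $\mu_L(E)$ is $0$ for $r\equiv1\bmod 8$ and $1$ for $r\equiv5\bmod 8$.
\end{theorem}

\begin{cor}\label{cor:SZ}
Let $E$ be as above. The localizations of $J_L(\Z_2)$ and of $S_2^{-\epsilon(L)}(N,\Z_2)$ at the ideal $(2,\ T_p-a_p(E)\ (p\nmid 2N))$ are isomorphic as Hecke modules if and only if $\dim\Sel_2(E/\Q)\le1$.
\end{cor}

For example, the curve $y^2+y=x^3+x^2-4x+2$ has discriminant $-571$ and rank $2$ (see~\cite{Cr}). Hence no isomorphism (\ref{id:SZ}) for $J^{\mathrm{cusp}}_{2,571}$ identifies the two lattices over $\Z_2$.

\subsection{The plus space}\label{ss:plus}
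Theorem~\ref{thm:jacobi} will be deduced from a result on general eigenforms. Let $N$ be odd and squarefree, with $t$ prime factors. Let $S^+_{k+1/2}(4N)$ be the space of cusp forms $g=\sum c(n)q^n$ of weight $k+\frac12$ on $\Gamma_0(4N)$ which are supported on the $n$ with $(-1)^kn\equiv0,1\bmod4$. For such $n$, the $n$-th coefficient of $g|T(p^2)$ is
\begin{equation}\label{id:hecke}
 c(p^2n)+\left(\frac{(-1)^kn}{p}\right)p^{k-1}c(n)+p^{2k-1}c(n/p^2)
\end{equation}
if $p\nmid N$ (including $p=2$), and $c(p^2n)$ if $p\mid N$. In integral weight we write $T_p$ also for the operator $U_p$ at a prime dividing the level.

Let $\F$ be a finite field of characteristic $2$. Let $f=\sum a_nq^n\in S_2(N,\F)$ be a normalized eigenform of all $T_p$, and let $\rb:G_\Q\to\SL(V)$ be the associated representation on a plane $V$ over $\F$. We denote decomposition and inertia groups by $G_p$ and $I_p$. Throughout the paper we assume:
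\begin{itemize}
\item[(H1)] $\rb$ is absolutely irreducible, and complex conjugation acts non-trivially;
\item[(H2)] $a_2\ne1$;
\item[(H3)] $a_p=1$ and $\rb(G_p)\neq1$ for every $p\mid N$.
\end{itemize}
We call $f$ \emph{minimal} if $\rb$ is ramified at every $p\mid N$. In that case (H3) is automatic.

For $p\mid N$, and for $p=2$ if $a_2\ne0$, there is a unique $G_p$-stable line $V_p^+\subset V$ such that $V/V_p^+$ is unramified with Frobenius eigenvalue $a_p$. We define $\Sel(f)\subset H^1(G_\Q,V)$ to be the space of classes which
\begin{itemize}
\item[$\cdot$] are unramified at every $p\nmid2N$;
\item[$\cdot$] come from $H^1(G_p,V_p^+)$ at every $p\mid N$, and at $p=2$ if $a_2\neq0$;
\item[$\cdot$] vanish on the upper ramification groups $G_2^u$ $(u>1)$ if $a_2=0$.
\end{itemize}
We put $s:=\dim\Sel(f)$ and
\[
 \EE_k(f):=\{g\in S^+_{k+1/2}(4N,\F)\ :\ g|T(p^2)=a_p\,g\ \text{ for all primes }p\}.
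\]

\begin{theorem}\label{thm:main}
We have $\dim\EE_1(f)=2^{s+t-1}$.
\end{theorem}

For a system of signs $\epsilon=(\epsilon_p)_{p\mid N}$, let $S^{+,\epsilon}_{3/2}(4N)$ consist of the forms such that $c(n)=0$ whenever $\left(\frac{-n}{p}\right)=-\epsilon_p$ for some $p\mid N$. In characteristic $0$ the plus space is the direct sum of these $2^t$ subspaces~\cite[Prop.~4]{Ko}.

\begin{theorem}\label{thm:signs}
Assume that $f$ is minimal. Then
\[
 \dim\big(\EE_1(f)\cap S^{+,\epsilon}_{3/2}(4N,\F)\big)=
 \begin{cases}
  2^{s-1},&\text{if } s\ge1,\\
  1,&\text{if } s=0\text{ and }\prod_p\epsilon_p=-1,\\
  0,&\text{if } s=0\text{ and }\prod_p\epsilon_p=1.
 \end{cases}
\]
\end{theorem}

\begin{cor}\label{cor:semistable}
Let $E/\Q$ be a semistable elliptic curve of conductor $N$, with negative discriminant, odd Tamagawa numbers and good supersingular reduction at $2$. Let $f$ be the reduction modulo $2$ of its newform. Then
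\[
 \dim\EE_1(f)=2^{t-1}\,\#\Sel_2(E/\Q).
\]
\end{cor}

In the ordinary case the formula extends to higher weights.

\begin{theorem}\label{thm:weights}
If $f$ is minimal and $a_2\ne0$, then $\dim\EE_k(f)=2^{s+t-1}$ for every $k\ge3$.
\end{theorem}

We make no claim when (H1)--(H3) fail. In particular, elliptic curves which are ordinary at $2$ or have positive discriminant are not covered, and neither is even level.

\subsection{The Hecke algebra}
Let $\T$ be the local factor at $f$ of the full Hecke algebra of $S_2(N,\F)$, and let $\mm$ be its maximal ideal. Let $\mm^{[2]}$ be the ideal generated by the squares of the elements of $\mm$. We show in \S\ref{sec:half} that $\dim\EE_1(f)=\dim\T/\mm^{[2]}$. Theorem~\ref{thm:main} is therefore a consequence of the following structure theorem.

\begin{theorem}\label{thm:algebra}
The ring $\T/\mm^{[2]}$ is an exterior algebra on $d=s+t-1$ generators:
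\[
 \T/\mm^{[2]}\cong\F[x_1,\dots,x_d]/(x_1^2,\dots,x_d^2).
\]
\end{theorem}

The main point is that the product $x_1\cdots x_d$ does not vanish. To prove this we construct one Galois representation over the exterior algebra which involves all Selmer classes at once. The construction uses the fact that in characteristic $2$ the Frobenius kernel of $\SL_2$ is a central extension of a commutative group by $\mu_2$. The only obstruction then lies in the Brauer group of $\Q$, and the Selmer conditions make it vanish locally. Afterwards we prove that this representation is modular of weight $2$ and level $N$.

\subsection{Earlier work}
The congruence $\theta\equiv1\bmod2$, which relates half-integral to integral weight, was used by Ono and Skinner~\cite{OS} to study quadratic twists. Burungale and Tian~\cite{BT} have recently studied coefficients of weight $3/2$ modulo $2$ through Galois representations, in connection with Selmer rank zero. Failures of multiplicity one for Jacobians of modular and Shimura curves are known, see Kilford~\cite{Ki} and Manning~\cite{Man}. The multiplicities in~\cite{Man} are also powers of $2$, but their exponents are local invariants.

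The work closest to Theorem~\ref{thm:algebra} is that of Dummigan~\cite{Du}. He related the $2$-Selmer group of an elliptic curve to the tangent space of a $2$-adic deformation ring, and he pointed out that the method of Taylor and Wiles~\cite{TW} does not identify that ring with a Hecke algebra. For representations with non-solvable image, results of this kind are due to Dickinson~\cite{Di} and Khare--Wintenberger~\cite{KW}. We include the dihedral case by allowing auxiliary primes at which Frobenius is an involution. They are chosen by a duality argument modeled on that of Ramakrishna~\cite{Ra2}, and Brochard's freeness criterion~\cite{Br} replaces patching. The Brauer group argument follows Tate's method for lifting projective representations~\cite[\S6]{Se}.

\medskip

Section~\ref{sec:half} reduces the problem to integral weight. Section~\ref{sec:local} introduces the deformation rings, and Section~\ref{sec:square} computes them modulo squares. In Section~\ref{sec:modular} we identify them with Hecke algebras. The results stated above are proved in Section~\ref{sec:proofs}.

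\section{Modular forms of half-integral weight modulo $2$}\label{sec:half}

The dimensions in question do not change when $\F$ is enlarged. We assume that $\F$ contains the eigenvalues of all elements of $\rb(G_\Q)$, and we let $\OO$ be its ring of Witt vectors. We denote by $S_w(N,\F)_f$ the generalized eigenspace for the system $(a_p)_p$. The pairing $(T,F)\mapsto a_1(F|T)$ identifies $\T$ with the dual of $S_2(N,\F)_f$, and $T_n$ with the $n$-th coefficient.

We shall use Kohnen's theorem~\cite[Thm.~2]{Ko} in the following form. The spaces $S^+_{k+1/2}(4N)$ and $S_{2k}(N)$ are isomorphic, with $T(p^2)$ corresponding to $T_p$ for all $p\nmid N$, including $p=2$. On newforms this also holds for $p\mid N$.

\begin{lemma}\label{lem:D}
Put $w=k+1$ if $k$ is odd and $w=k+4$ if $k$ is even. Then
\[
 D:\ \sum c(n)q^n\longmapsto\sum c(4n)q^n
\]
maps $S^+_{k+1/2}(4N,\F)$ to $S_w(N,\F)$, and
\begin{equation}\label{id:square}
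 D(g|T(p^2))=(Dg)|T_p^2\quad\text{for every prime }p.
\end{equation}
On $\ker D$, the operator $T(4)$ is the identity if $k=1$ and is zero if $k\ge2$.
\end{lemma}

\begin{proof}
Let $g\in S^+_{k+1/2}(4N,\Z)$. Write $g(\tau)=h_0(4\tau)+h_1(4\tau)$ with $h_0=\sum c(4n)q^n$. Put $\Lambda=A_1$ for odd $k$ and $\Lambda=E_7$ for even $k$. By the correspondence between the plus space and Jacobi forms of index one (\cite{Kr}, \cite[Thm.~6.1]{Ib}), the pair $(h_0,h_1)$ is a cusp form on $\Gamma_0(N)$ for the dual of the Weil representation of $\Lambda$. Let $\Theta_0$ and $\Theta_1$ be the theta series of the two classes of $\Lambda^\sharp/\Lambda$. Then $h_0\Theta_0+h_1\Theta_1\in S_w(N,\Z)$. Pairing $x$ with $-x$ gives $\Theta_0\equiv1$ and $\Theta_1\equiv0$ modulo $2$. This proves the first assertion.

Let $F=\sum b(n)q^n$ be a form modulo $2$. For $p\nmid2N$, the $n$-th coefficient of $F|T_p^2$ is $b(p^2n)+\delta\, b(n)+b(n/p^2)$, where $\delta=1$ if $p\nmid n$ and $\delta=0$ otherwise. For $p\mid2N$ it is $b(p^2n)$. Comparison with (\ref{id:hecke}) gives (\ref{id:square}). The last assertion follows from (\ref{id:hecke}) with $p=2$, since an element of $\ker D$ is supported on odd indices.
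\end{proof}

Let $\EE'_k$ be the eigenspace for the system $(a_p^2)_p$ in $S^+_{k+1/2}(4N,\F)$, and let $\mathcal G'_k$ be the generalized eigenspace. Squaring the coefficients gives a semilinear bijection $\EE_k(f)\to\EE'_k$. It preserves the spaces $S^{+,\epsilon}_{3/2}(4N,\F)$.

\begin{prop}\label{prop:D}
The map $D:\mathcal G'_1\to S_2(N,\F)_f$ is bijective. It identifies the dual of $\EE'_1$ with $\T/\mm^{[2]}$, and the functional $c(4n)$ with $T_n$.
\end{prop}

\begin{proof}
Let $S'\subset S^+_{3/2}(4N,\F)$ and $S''\subset S_2(N,\F)$ be the largest stable subspaces on which $T(4)-1$, respectively $T_2-1$, is invertible. They have the same dimension by Kohnen's theorem. Since $T_2^2-1=(T_2-1)^2$, Lemma~\ref{lem:D} shows that $D$ maps $S'$ injectively, hence bijectively, to $S''$.

By (H2) we have $\mathcal G'_1\subset S'$ and $S_2(N,\F)_f\subset S''$. The map $D$ carries $T(p^2)-a_p^2$ to $(T_p-a_p)^2$, and the latter elements generate $\mm^{[2]}$. Both assertions follow.
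\end{proof}

\section{Deformation rings}\label{sec:local}

\subsection{The residual representation}
Put $G:=\rb(G_\Q)$ and $H:=\ker\rb$. A non-trivial element of $\SL(V)$ is either an involution, with trace zero, or has odd order and two distinct eigenvalues. We write $\ad=\mathrm{End}(V)$, and $\ad^0$ for the subspace of trace zero. Note that $\ad^0$ contains the scalars.

Let $W\subset\mathrm{Sym}^2V$ be the plane of squares. The map $v\mapsto v^2$ is a semilinear $G$-isomorphism $V\to W$. We fix a volume form on $V$ and use only bases $e_1,e_2$ of volume $1$. The equivariant map
\begin{equation}\label{id:pi}
 \pi:\ad^0\to W,\qquad \begin{pmatrix}a&b\\c&a\end{pmatrix}\mapsto be_1^2+ce_2^2
\end{equation}
is surjective, and its kernel consists of the scalars. The form $\tr(XY)$ on $\ad^0$ descends to a non-degenerate alternating form on $W$.

\begin{lemma}\label{lem:image}
We have $H^1(G,\ad)=0$, and the fixed field of $H$ does not contain $\sqrt{-1}$.
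\end{lemma}

\begin{proof}
By Dickson's classification, $G$ is conjugate to $\SL_2(\F_{2^m})$ with $m\ge2$, or is dihedral of order $2n$ with $n$ odd. In the first case $G$ is perfect, and the vanishing is~\cite[Lemma~42]{Di} (see also~\cite[Lemma~4.3]{KW}).

In the second case $V$ is free over a Sylow $2$-subgroup, so $V$, $W$ and $\ad$ are projective. Moreover $\rb(I_2)$ has odd order. Indeed, if $a_2=0$, then $I_2$ acts by the fundamental characters of level two~\cite[Thm.~2.6]{Ed}. If $a_2\ne0$, then $\rb(G_2)$ is reducible~\cite[Thm.~2.5]{Ed} and contains a non-trivial element of odd order by (H2). It contains no involution, since the involutions of $G$ exchange the eigenlines of that element. Hence the unique quadratic subfield of the fixed field of $H$ is unramified at $2$.
\end{proof}

\subsection{The deformation problems}
An \emph{admissible level} is an odd squarefree multiple $M$ of $N$ such that $\rb(\Frob_\ell)\ne1$ for every prime $\ell\mid M/N$, together with an eigenvalue $\alpha_\ell$ of $\rb(\Frob_\ell)$ for each such $\ell$. We put $V_\ell^+:=(\rb(\Frob_\ell)-\alpha_\ell)V$. Let $\Sigma_M$ be the set of primes dividing $M$, together with $2$ if $a_2\ne0$. Let $\omega(M)$ be the number of prime factors of $M$, and let $\Delta_M$ be the quotient of $(\Z/M\Z)^\times$ by the squares and $-1$.

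Let $A$ be an Artin local $\F$-algebra with residue field $\F$, and put $V_A=V\otimes A$. A \emph{line} in $V_A$ is a free direct summand of rank one. A finite $G_2$-module is called \emph{flat} if it is the generic fibre of a finite flat group scheme over $\Z_2$. Flatness is preserved by finite sums, subquotients and unramified twists.

\begin{df}\label{df:def}
A local point at a prime $p$ is a lift $\rho:G_p\to\mathrm{GL}(V_A)$ of $\rb|_{G_p}$, with the following data and conditions.
\begin{itemize}
\item[(i)] If $p\nmid2M$, then $\rho$ is unramified.
\item[(ii)] If $p\in\Sigma_M$, we are given a $G_p$-stable line $X_p$ lifting $V_p^+$ such that $G_p$ acts on $V_A/X_p$ by an unramified character $\eta_p$.
\item[(iii)] If $p=2$, then $\det\rho$ is unramified. If moreover $a_2=0$, then $\rho$ is flat.
\end{itemize}
We let $\DD_M(A)$ be the set of tuples $(\rho,(X_p)_{p\in\Sigma_M})$, where $\rho$ is a lift of $\rb$ which gives a local point at every prime and whose determinant factors through $\Delta_M$. We let $\DD_M^0(A)$ be the subset where $\det\rho=1$.
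\end{df}

These functors are pro-representable (see~\cite{Ra1} for the flatness condition). So are their quotients by conjugation, and we denote the rings representing the quotients by $R_M$ and $R_M^0$. Since $\rb$ is absolutely irreducible, $\DD^0_M$ itself is represented by $R_M^0[[u_1,u_2,u_3]]$. The determinant makes $R_M$ an $\F[\Delta_M]$-algebra, and $R_M^0=R_M\otimes_{\F[\Delta_M]}\F$.

If $p\in\Sigma_M$ and $g\in G_p$ satisfies $\rb(g)\ne1$, then
\begin{equation}\label{id:line}
 X_p=(\rho(g)-\eta_p(g))V_A.
\end{equation}

\begin{lemma}\label{lem:generators}
The ring $R_M^0$ is topologically generated by the elements $\tr\rho(\Frob_p)$ $(p\nmid2M)$ and $\eta_p(\Frob_p)$ $(p\in\Sigma_M)$. If $f$ is minimal, the traces alone generate $R_N^0$.
\end{lemma}

\begin{proof}
By Carayol's theorem~\cite{Ca}, the universal representation descends to the closed subalgebra generated by these elements. By (\ref{id:line}) so do the lines, and hence this subalgebra is the whole ring. In the minimal case we may take $g\in I_p$ for $p\mid N$, so that $\eta_p(g)=1$. If $2\in\Sigma_N$, then $\eta_2(\Frob_2)$ is obtained from the trace by Hensel's lemma, because $a_2\ne a_2^{-1}$.
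\end{proof}

We transport the Selmer conditions to $W$ as follows. For $p\in\Sigma_M$, let $W_p^+$ be the line of squares of elements of $V_p^+$, and let $F_p\subset H^1(G_p,W)$ be the image of $H^1(G_p,W_p^+)$. For $p\nmid2M$, let $F_p$ be the space of unramified classes. If $a_2=0$, let $F_2$ consist of the classes which vanish on $G_2^u$ for all $u>1$. Let $Z_M$ be the space of cocycles $G_\Q\to W$ whose class lies in $F_p$ at every prime $p$. Then
\begin{equation}\label{id:Z}
 \dim Z_N=s+2.
\end{equation}
By (H1), the modules $V$, $W$ and $\ad$ are free over $\F[G_\infty]$, so their first cohomology at the real place vanishes.

\subsection{The supersingular case}
Suppose that $a_2=0$. Since $I_2$ acts by the fundamental characters of level two and $\det\rb=1$, we have $V|_{G_2}\cong V_0\otimes\F$. Here $V_0$ is the irreducible two-dimensional $\F_2$-representation of $\mathrm{Gal}(K/\Q_2)\cong S_3$, where $K=\Q_2(\zeta_3,\sqrt[3]{2})$. For the same reason $V_0\cong E_0[2]$ for every elliptic curve $E_0/\Q_2$ with good supersingular reduction. As $\rb(I_2)$ has order $3$, we have a decomposition of $G_2$-modules
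\[
 \ad=\mathfrak c\oplus W,\qquad \mathfrak c:=\ad^{I_2},
\]
where the second summand lies in $\ad^0$ and is identified with $W\cong V_0\otimes\F$ by $\pi$. To a cocycle $c$ with values in $\ad$ we attach the lift $(1+\ve c)\rb$ over $\F[\ve]=\F[\ve]/(\ve^2)$.

We recall Fontaine's bound~\cite{Fo}: for $u>1$, the group $G_2^u$ acts trivially on every flat module killed by $2$.

\begin{lemma}\label{lem:ss}
Suppose that $a_2=0$.
\begin{itemize}
\item[(i)] The space $F_2$ is a line, spanned by the Kummer image of $E_0(\Q_2)$.
\item[(ii)] The flat classes in $H^1(G_2,\ad)$ form the plane $H^1_{\mathrm{ur}}(G_2,\mathfrak c)\oplus F_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Both assertions follow by extension of scalars from the corresponding ones for $V_0$. So we work over $\F_2$.

(i) The module $V_0$ is projective over $\F_2[S_3]$. By local class field theory, $H^1(G_2,V_0)=\Hom_{S_3}(K^\times,V_0)$, and $F_2$ consists of the homomorphisms which vanish on the unit group $U_K^4$. The group $K^\times/K^{\times2}U_K^4$ has a filtration with quotients $\Z/2\Z$, $U_K^1/U_K^2$ and $U_K^3/U_K^4$. Inertia acts non-trivially only on the second of these, which has order $4$. Hence $\dim F_2\le1$. The Kummer image has order $2$. It consists of flat extensions of $\Z/2\Z$ by $V_0$, so it lies in $F_2$.

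(ii) We use Fontaine's classification, for which we refer to~\cite[\S1]{Co}. Unipotent finite flat group schemes over $\Z_2$ killed by $2$ are anti-equivalent to Honda systems $(\mathsf M,\mathsf L)$. Here $\mathsf M$ is a Dieudonn\'e module killed by $2$ on which $\mathsf V$ is nilpotent, $\mathsf M=\mathsf L\oplus\mathsf F\mathsf M$, and $\mathsf V$ is injective on $\mathsf L$. The classification is compatible with unramified base change, and the generic fibre functor is fully faithful on these group schemes.

A flat model of $V_0$, or of a self-extension of $V_0$, has no \'etale or multiplicative part. So the classification applies. The system of $V_0$ has a basis $e,\mathsf Fe$ with $\mathsf L=\F_2e$ and $\mathsf Ve=\mathsf Fe$. The system of a self-extension is free over $\F_2[\ve]$ with a basis $e,\mathsf Fe$, where $e$ generates $\mathsf L$ and
\[
 \mathsf Ve=(1+\delta\ve)\mathsf Fe+b\ve e\qquad(\delta,b\in\F_2).
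\]
The relations $\mathsf{VF}=\mathsf{FV}=0$ then amount to $\mathsf V\mathsf Fe=0$ and $\mathsf F^2e=b\ve\mathsf Fe$. The pair $(\delta,b)$ is arbitrary and does not depend on $e$. Hence there are exactly four flat classes.

The class with $(\delta,b)=(1,0)$ splits over an unramified extension: replace $e$ by $(1+x\ve)e$, where $x^2+x^{1/2}=1$. So it spans the line $H^1_{\mathrm{ur}}(G_2,\ad)=H^1_{\mathrm{ur}}(G_2,\mathfrak c)$.

Let $c$ be the class with $(\delta,b)=(0,1)$. Over $\F_4=\F_2(\zeta)$ its system has the automorphism
\[
 e\mapsto\zeta e,\qquad \mathsf Fe\mapsto\zeta^2\mathsf Fe,\qquad
 \ve e\mapsto\zeta^2\ve e,\qquad \ve\mathsf Fe\mapsto\zeta\ve\mathsf Fe.
\]
This induces two different elements $\xi\ne\xi'$ of the field $\mathfrak c\cong\F_4$ on the two copies of $V_0$. Thus $\xi c=c\xi'$ after restriction to $\Q_2(\zeta_3)$. So the $\mathfrak c$-component of $c$ vanishes over $\Q_2(\zeta_3)$ and is unramified. It follows that the $W$-component of $c$ is a non-zero flat class. It lies in $F_2$ by Fontaine's bound, and (ii) follows from (i).
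\end{proof}

\subsection{The tangent space}
Let $\widetilde Z_p$ be the vector space of local points over $\F[\ve]$, and let $L_p$ be its image in $H^1(G_p,\ad)$. The trace form identifies $\ad$ with its Cartier dual. Let $H_M^\perp\subset H^1(G_\Q,\ad)$ be the space of classes which lie in the annihilator $L_p^\perp$ at every prime $p$. We write $\edim$ for the embedding dimension.

\begin{lemma}\label{lem:tangent}
We have $\edim R_M\le\omega(M)-1+\dim H_M^\perp$.
\end{lemma}

\begin{proof}
We first show that $\dim\widetilde Z_p\le5$ for $p\mid2M$.

Let $p\mid M$. The line $X_p$ and the character $\eta_p$ contribute at most one dimension each. When both are constant, the cocycle takes values in $\mathfrak u=\Hom(V,V_p^+)$. The Euler characteristic formula and local duality give
\[
 \dim Z^1(G_p,\mathfrak u)=2+\dim\Hom_{G_p}(V_p^+,V)=3,
\]
since $G_p$ does not act by scalars.

Let $p=2$ and $a_2\ne0$. The line and the two unramified diagonal characters contribute at most three dimensions. The remaining cocycles take values in the non-trivial character $\Hom(V/V_2^+,V_2^+)$, and they form a space of dimension $2$. If $p=2$ and $a_2=0$, then $\dim L_2=2$ by Lemma~\ref{lem:ss}, and the coboundaries have dimension $3$.

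Now let $\kappa_p$ be the dimension of the kernel of $\widetilde Z_p\to Z^1(G_p,\ad)$, and put $h_p=\dim H^0(G_p,\ad)$. Then
\[
 \kappa_p+\dim L_p-h_p=\dim\widetilde Z_p-4\le1.
\]
The tangent space of $R_M$ maps to the Selmer group defined by the $L_p$, with a kernel of dimension at most $\sum\kappa_p$. By the Greenberg--Wiles formula~\cite[Thm.~8.7.9]{NSW}, this Selmer group has dimension
\[
 \dim H_M^\perp+\sum_{p\mid2M}(\dim L_p-h_p)-2,
\]
where the last term comes from the real place. The lemma follows.
\end{proof}

\section{Deformations modulo squares}\label{sec:square}

In this section $(A,\nn)$ is an Artin local $\F$-algebra with residue field $\F$ such that $x^2=0$ for all $x\in\nn$. Products of distinct elements of $\nn$ need not vanish. Our aim is the following result.

\begin{theorem}\label{thm:R}
We have $R_N^0/\mm^{[2]}\cong\F[x_1,\dots,x_d]/(x_1^2,\dots,x_d^2)$ with $d=s+t-1$. Here $\mm$ denotes the maximal ideal of $R_N^0$.
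\end{theorem}

\subsection{A central extension}
An element $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(A)$ acts on $W\otimes A$ through its reduction $\bar\gamma$, since the squares of its entries depend only on $\bar\gamma$. We also have
\[
 \gamma(e_1e_2)=e_1e_2+ab\,e_1^2+cd\,e_2^2.
\]
We define
\[
 \Pi(\gamma):=\gamma(e_1e_2)-\bar\gamma(e_1e_2)\in W\otimes\nn.
\]
A change of basis alters $e_1e_2$ by an element of $W$, so $\Pi$ is independent of the basis. For the same reason $\Pi(\gamma\gamma')=\Pi(\gamma)+\bar\gamma\,\Pi(\gamma')$. The map $\gamma\mapsto(\Pi(\gamma),\bar\gamma)$ gives an exact sequence
\begin{equation}\label{id:ext}
 1\to1+\nn\to\SL_2(A)\to(W\otimes\nn)\rtimes\SL_2(\F)\to1,
\end{equation}
where $1+\nn$ is embedded by scalar matrices. Indeed, surjectivity is seen on upper and lower unipotent matrices. An element of the kernel has $b=c=0$ and $d=a^{-1}=a$. Note that the group $1+\nn$ is killed by $2$.

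To a lift $\rho$ of determinant $1$ we attach the cocycle $z_\rho:=\Pi\circ\rho$. By conjugating $\rho$ we can change $z_\rho$ by any coboundary. If $\rho=(1+\ve c)\rb$, then $z_\rho=\ve\,\pi(c)$.

\subsection{Local and global lifts}
\begin{lemma}\label{lem:local_lift}
Let $M$ be an admissible level and let $p$ be a prime. A cocycle $z:G_p\to W\otimes\nn$ is of the form $z_\rho$ for a local point of determinant $1$ if and only if its class lies in $F_p\otimes\nn$. If this holds and $p\mid N$, then the line $X_p$ lifting $V_p^+$ can be prescribed arbitrarily.
\end{lemma}

\begin{proof}
For $p\nmid2M$ it suffices to lift the image of Frobenius in (\ref{id:ext}).

Let $p\in\Sigma_M$, and take $e_1\in V_p^+$. A local point is conjugate to an upper triangular one, whose cocycle takes values in $W_p^+\otimes\nn$. Conversely, we may assume that $z$ takes values there. Let $B(\F)$ be the upper triangular subgroup of $\SL_2(\F)$. The group
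\[
 \left\{\begin{pmatrix}a&b\\0&a^{-1}\end{pmatrix}\ :\ a\in\F^\times,\ b\in A\right\}
\]
maps isomorphically onto $(W_p^+\otimes\nn)\rtimes B(\F)$. This gives a lift $\rho$ with the same diagonal characters as $\rb$, and these are unramified.

If $p\mid N$, this lift has the form $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ by (H3), where $b:G_p\to A$ is additive. For every $y\in\nn$, the relation $y^2=0$ gives
\[
 \rho(g)(e_1+ye_2)=(1+yb(g))(e_1+ye_2).
\]
So the line spanned by $e_1+ye_2$ is stable. The group $G_p$ acts on it, and on the quotient, by the character $\chi=1+yb$ with values in $1+\nn$. Thus $\rho\otimes\chi$, together with this line, is a local point with the same cocycle.

Finally, let $p=2$ and $a_2=0$. The condition is necessary by Fontaine's bound. Conversely, by Lemma~\ref{lem:ss} there is a flat lift over $\F[\ve]$ of determinant $1$ with cocycle $\ve z_0$, where the class of $z_0$ spans $F_2$. The cocycle $z$ is cohomologous to $xz_0$ for some $x\in\nn$. Since $x^2=0$, we can push this lift forward along $\ve\mapsto x$. The result is flat, being a quotient of a sum of flat modules.
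\end{proof}

\begin{prop}\label{prop:lift}
Let $M$ be an admissible level. Every $z\in Z_M\otimes\nn$ equals $z_\rho$ for some point of $\DD_M^0(A)$, and the lines $X_p$ for $p\mid N$ can be prescribed arbitrarily.
\end{prop}

\begin{proof}
For each prime $p$ choose a local point $\rho_p$ by Lemma~\ref{lem:local_lift}, with the prescribed line if $p\mid N$. At the real place $z$ is a coboundary, so it has a lift there as well.

The obstruction to lifting the homomorphism $(z,\rb)$ through (\ref{id:ext}) lies in
\[
 H^2(G_\Q,1+\nn)\cong\mathrm{Br}(\Q)[2]\otimes_{\F_2}(1+\nn).
\]
It vanishes at every place, and hence it vanishes by the Brauer--Hasse--Noether theorem. Let $\rho$ be a lift. Then $\rho|_{G_p}=\rho_p\otimes\chi_p$ for characters $\chi_p:G_p\to1+\nn$, almost all of which are unramified. By the Kronecker--Weber theorem there is a character $\chi:G_\Q\to1+\nn$ which agrees with $\chi_p$ on $I_p$ for every $p$. Then $\rho\otimes\chi$ has determinant $1$ and cocycle $z$, and it is an unramified twist of $\rho_p$ at every $p$.
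\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:R}]
For each $p\mid N$ fix a basis with $e_1\in V_p^+$, and write $X_p=A(e_1+y_pe_2)$ with $y_p\in\nn$. By Lemma~\ref{lem:local_lift} and Proposition~\ref{prop:lift} we have a surjection
\begin{equation}\label{id:param}
 \DD_N^0(A)\to(Z_N\oplus\F^t)\otimes\nn,\qquad(\rho,(X_p))\mapsto(z_\rho,(y_p)_{p\mid N}),
\end{equation}
which is natural in $A$.

We claim that it is injective for $A=\F[\ve]$, where it is linear. A point of the kernel has $\rho=\rb\otimes\chi$ for a character $\chi$ with values in $1+\F\ve$. This character is unramified outside $2N$, and it is unramified at $p\mid N$ because $y_p=0$. If $a_2\ne0$, then $X_2=V_2^+\otimes A$ by (H2), so $\chi$ is unramified at $2$. If $a_2=0$, then $\chi$ is unramified at $2$ by Lemma~\ref{lem:ss}(ii), since the scalars lie in $\mathfrak c$. Hence $\chi=1$, which proves the claim.

On the category of our algebras $A$, the map (\ref{id:param}) corresponds by (\ref{id:Z}) to a ring homomorphism
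\[
 \F[x_1,\dots,x_{s+t+2}]/(x_i^2)\longrightarrow(R_N^0/\mm^{[2]})[u_1,u_2,u_3]/(u_1^2,u_2^2,u_3^2).
\]
It is surjective by the claim. It has a left inverse because (\ref{id:param}) is surjective for all $A$. So it is an isomorphism. Therefore $R_N^0/\mm^{[2]}$ has embedding dimension $d=s+t-1$ and dimension $2^d$ over $\F$, and the theorem follows.
\end{proof}

\section{Deformation rings and Hecke algebras}\label{sec:modular}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:RT}
There is an isomorphism $R_N^0\cong\T$ which sends $\tr\rho(\Frob_p)$ to $T_p$ for $p\nmid2N$, and $\eta_p(\Frob_p)$ to $T_p$ for $p\in\Sigma_N$.
\end{theorem}

\subsection{Hecke algebras}
Let $M$ be an admissible level, and let $\Gamma_M$ be the kernel of $\Gamma_0(M)\to\Delta_M$. Applying $F(q)\mapsto F(q)-\alpha_\ell^{-1}F(q^\ell)$ to $f$ for each $\ell\mid M/N$, we obtain an eigenform $f_M$ on which $T_\ell$ acts by $\alpha_\ell$. Let $\widetilde\T_M$ be the local factor at $f_M$ of the full Hecke algebra of $S_2(\Gamma_M,\OO)$, diamond operators included. Put $\T_M:=\widetilde\T_M\otimes\F$, and define $\T_M^0$ in the same way for $\Gamma_0(M)$. Thus $\T_N^0=\T$. Each of these algebras is dual to the space on which it acts.

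\begin{lemma}\label{lem:odd}
Suppose that $a_2=0$, and let $M'$ be an odd multiple of $N$. Let $F\in S_2(\Gamma_1(M'),\F)$ be killed by a power of $T_p-a_p$ for each $p\nmid2M'$. If all coefficients of $F$ of odd index vanish, then $F=0$.
\end{lemma}

\begin{proof}
By Katz~\cite{Ka} we have $F=h(q^2)$, where $h$ is a cusp form of weight one in characteristic $2$. Suppose that $F\ne0$. After enlarging $\F$, we may replace $h$ by an eigenvector of the diamond operators and of all $T_p$ with $p\nmid M'$, having eigenvalue $a_p$ for odd $p$. Then $h|U_2=\lambda h+\delta h(q^2)$ with $\delta\ne0$, and $h(q^2)|U_2=h$. Both $h(q^2)$ and the product of $h$ with the Hasse invariant have weight $2$, and $U_2$ is invertible on their span. So $\rb$ arises from an ordinary form of weight $2$. This contradicts the irreducibility of $\rb|_{G_2}$.
\end{proof}

\begin{lemma}\label{lem:surj}
There are surjections $R_M\to\T_M$ and $R_M^0\to\T_M^0$ which send $\tr\rho(\Frob_p)$ to $T_p$ for $p\nmid2M$, and $\eta_p(\Frob_p)$ to $T_p$ for $p\in\Sigma_M$. The first is a map of $\F[\Delta_M]$-algebras.
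\end{lemma}

\begin{proof}
The ring $\widetilde\T_M$ is reduced, since the weight is $2$ and $M$ is squarefree~\cite{CE}. By~\cite{Ca} there is a lift $\rho$ of $\rb$ over $\widetilde\T_M$ such that $\rho(\Frob_p)$ has trace $T_p$ and determinant $p\langle p\rangle$ for $p\nmid2M$.

For $p\in\Sigma_M$, let $\eta_p$ be the unramified character which sends $\Frob_p$ to $T_p$ if $p$ is odd, and to the unit root of $X^2-T_2X+2\langle2\rangle$ if $p=2$. At each point of $\widetilde\T_M$ of characteristic $0$, the representation $\rho|_{G_p}$ has $\eta_p$ as a quotient (\cite[Thm.~3.1]{DDT}, \cite{Wi}). Choose $g\in G_p$ with $\rb(g)\neq1$. The matrix $\rho(g)-\eta_p(g)$ has determinant zero and non-zero reduction, so its image is a line $X_p$. For every $g'\in G_p$, the image of $\rho(g')-\eta_p(g')$ lies in $X_p$ at each point of characteristic $0$, and hence over $\widetilde\T_M$. Thus $X_p$ is stable with quotient $\eta_p$.

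The module underlying $\rho$ is a lattice in a sum of subrepresentations of the rational Tate module of $J_1(M)$, which has good reduction at $2$. So its reduction modulo $2$ is flat. We obtain a point of $\DD_M(\T_M)$, and hence a map $R_M\to\T_M$.

The image contains the diamond operators and all $T_n$ with $n$ odd. If $a_2\ne0$, it also contains $T_2$. If $a_2=0$, the $T_n$ with $n$ odd already span $\T_M$, by duality and Lemma~\ref{lem:odd}. The assertion for $\T_M^0$ follows by passing to the quotient.
\end{proof}

\begin{lemma}\label{lem:free}
Suppose that $M$ has a prime factor $\ell_0\equiv3\bmod4$.
\begin{itemize}
\item[(i)] $\T_M$ is free over $\F[\Delta_M]$, and $\T_M\otimes_{\F[\Delta_M]}\F=\T_M^0$.
\item[(ii)] Every element of $S_2(\Gamma_1(M),\F)$ fixed by the diamond operators lies in $S_2(M,\F)$.
\end{itemize}
\end{lemma}

\begin{proof}
An automorphism of order $4$ of an elliptic curve has square $-1$, so it preserves no subgroup of order $\ell_0$. Since $M$ is squarefree, the group $(\Z/M\Z)^\times/\pm1$ acts freely on the cusps of $X_1(M)$. Hence it acts on $X_1(M)_\OO$ with stabilizers of odd order. Thus $X_1(M)\to X_0(M)$ is tamely ramified in characteristic $2$. Invariant regular differentials descend along such a map, which gives (ii).

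It also follows that the curve $X$ of $\Gamma_M$ is an \'etale Galois cover of $X_0(M)_\OO$ with group $\Delta_M$. Put $P:=H^0(X,\Omega^1(\mathrm{cusps}))$. Its formation commutes with reduction, as $H^1$ vanishes. By descent and the Riemann--Roch theorem,
\[
 \dim P\otimes\F=\#\Delta_M\cdot\dim(P\otimes\F)^{\Delta_M}.
\]
Since $\Delta_M$ is a $2$-group, this implies that $P\otimes\F$ is free over $\F[\Delta_M]$. So $P$ is free over $\OO[\Delta_M]$. The local factor of $P$ at $f_M$ consists of cusp forms, because $\rb$ is irreducible. This factor and its dual $\widetilde\T_M$ are therefore free. The coinvariants of $\widetilde\T_M$ are then dual to the invariant forms, and (i) follows.
\end{proof}

\subsection{The choice of auxiliary primes}
\begin{prop}\label{prop:primes}
If $H_M^\perp\ne0$, then there is an admissible level $M\ell$ such that $H_{M\ell}^\perp$ is a proper subspace of $H_M^\perp$.
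\end{prop}

\begin{proof}
Let $\ell\nmid2M$ be a prime with $g:=\rb(\Frob_\ell)\ne1$. Choose an eigenvalue $\alpha_\ell$, and put $Y:=g-\alpha_\ell$. For an unramified class $c\in H^1(G_\ell,\ad)$ we put
\[
 \lambda_\ell(c):=\tr(Y\,c(\Frob_\ell)).
\]
The space $L_\ell$ for the level $M\ell$ has the following properties.
\begin{itemize}
\item[(a)] If $c$ is unramified and $\lambda_\ell(c)\ne0$, then $c\notin L_\ell^\perp$.
\item[(b)] If $g$ has odd order, then $L_\ell$ contains all unramified classes.
\item[(c)] If $g$ is an involution, then $L_\ell$ contains the kernel of $\lambda_\ell$.
\end{itemize}
For (a), let $\chi:G_\ell\to\F_2$ be a ramified character. The cocycle $\chi Y$ gives a class of $L_\ell$, since $Y$ has image $V_\ell^+$, and its local pairing with $c$ is $\lambda_\ell(c)$. Property (b) follows from Hensel's lemma. For (c), note that
\[
 \det\big((1+\ve c(\Frob_\ell))g-1\big)=\ve\,\lambda_\ell(c).
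\]
When this vanishes, the image of the matrix on the left is a suitable line $X_\ell$.

Now let $c$ be a cocycle representing a non-zero class of $H_M^\perp$. By Lemma~\ref{lem:image}, the span $U$ of $c(H)$ is a non-zero $G$-submodule of $\ad$. We have $c(h\sigma)=c(h)+c(\sigma)$ for $h\in H$ and $\sigma\in G_\Q$. So if $g\in G$ is non-trivial and has an eigenvalue $\alpha$ with $\tr((g-\alpha)U)\neq0$, then Chebotarev's theorem gives a prime $\ell$ such that
\begin{equation}\label{id:choice}
 \rb(\Frob_\ell)=g,\qquad\alpha_\ell=\alpha,\qquad\lambda_\ell(c)\ne0.
\end{equation}
If $g$ can be taken of odd order, the proposition follows from (a) and (b).

Suppose that it cannot. Take an eigenbasis for a non-trivial element of odd order. Then $U$ is orthogonal to the diagonal matrices, so it consists of antidiagonal ones. Hence $\pi$ embeds $U$ in the irreducible module $W$. It follows that $U$ is the whole antidiagonal plane, and that $\ad=U\oplus U^\perp$. The $U^\perp$-component of $c$ vanishes on $H$, so it is a coboundary. We may thus assume that $c$ takes values in $U\subset\ad^0$.

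We claim that $\pi(c)\in Z_M$. By Lemma~\ref{lem:local_lift}, every class of $F_p$ is the image under $\pi$ of a class of $H^1(G_p,\ad^0)$ which maps into $L_p$. Since the trace form on $\ad^0$ factors through $\pi$, the class of $\pi(c)$ at $p$ lies in $F_p^\perp$. But $F_p^\perp=F_p$. For $p\in\Sigma_M$ this holds because both spaces equal the kernel of $H^1(G_p,W)\to H^1(G_p,W/W_p^+)$. For the remaining primes it follows from Tate duality and Lemma~\ref{lem:ss}(i). This proves the claim.

By Proposition~\ref{prop:lift} there is a global cocycle $c'$, whose class lies in $L_p$ for the level $M$ at every $p$, such that $c'-c$ takes scalar values. Let $g$ be the image of complex conjugation. Then $Y=g-1$ is a non-scalar element of $\ad^0$, so $\tr(YU)\ne0$. Choose $\ell$ as in (\ref{id:choice}). Since $\tr Y=0$, we have $\lambda_\ell(c')=\lambda_\ell(c)\ne0$.

Let $c''\in H_{M\ell}^\perp$. Its local pairing with $c'$ vanishes at every place other than $\ell$. By the reciprocity law it also vanishes at $\ell$. By (c), the class $c''$ is then orthogonal to all unramified classes at $\ell$, so it is unramified there. Hence $c''\in H_M^\perp$. Finally $c\notin H_{M\ell}^\perp$ by (a).
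\end{proof}

\subsection{Removing the auxiliary primes}
\begin{lemma}\label{lem:descent}
Let $M$ and $M\ell$ be admissible levels such that $R^0_{M\ell}\to\T^0_{M\ell}$ is an isomorphism. If $\rb(\Frob_\ell)$ is an involution, assume that $M$ has a prime factor congruent to $3$ modulo $4$. Then $R^0_M\to\T_M^0$ is an isomorphism.
\end{lemma}

\begin{proof}
Put $R=R_M^0$. It suffices to show that $\dim_\F R\le\dim_\F\T_M^0$.

Suppose first that $\rb(\Frob_\ell)$ has odd order. A lift unramified at $\ell$ has a unique line $X_\ell$, so $R$ is a quotient of $R_{M\ell}^0$. A form on $\Gamma_0(M\ell)$ which is new at $\ell$ has unipotent residual representation on $G_\ell$, so it is not congruent to $f_{M\ell}$. Each eigenform congruent to $f_M$ has exactly one $\ell$-stabilization congruent to $f_{M\ell}$. Hence $\dim\T^0_{M\ell}=\dim\T_M^0$, and the inequality follows.

Suppose now that $\rb(\Frob_\ell)$ is an involution. Let $\rho$ be the universal representation over $R$, and put
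\[
 \tau:=\tr\rho(\Frob_\ell),\qquad R':=R[y]/(y^2+\tau y+1)=R\oplus Ry.
\]
The image of $\rho(\Frob_\ell)-y$ is a line $X_\ell$ over the local ring $R'$. We obtain a homomorphism $\varphi:\T^0_{M\ell}\cong R^0_{M\ell}\to R'$ with $\varphi(T_\ell)=y$.

Let $\mathcal N$ be the set of all positive integers if $a_2\ne0$, and the set of odd positive integers if $a_2=0$. For $n\in\mathcal N$ we define $b_n\in R$ by the Hecke relations of level $M$, starting from
\[
 b_p=\tr\rho(\Frob_p)\quad(p\nmid2M),\qquad b_p=\eta_p(\Frob_p)\quad(p\in\Sigma_M).
\]
The $b_n$ span a dense subspace of $R$ by Lemma~\ref{lem:generators}. Comparing the Euler factors at $\ell$ and using $y^{-1}=y+\tau$, we find
\begin{equation}\label{id:stab}
 \varphi(T_n)=b_n+(y+\tau)\,b_{n/\ell}\qquad(n\in\mathcal N),
\end{equation}
where $b_{n/\ell}=0$ if $\ell\nmid n$.

Let $\lambda$ be a continuous linear form on $R$. Applying $\lambda$ to the coefficient of $y$ in $\sum\varphi(T_n)q^n$ gives a form $F'\in S_2(M\ell,\F)$ in the generalized eigenspace of $f_{M\ell}$. By (\ref{id:stab}), its $n$-th coefficient is $\lambda(b_{n/\ell})$ for $n\in\mathcal N$. It follows that all coefficients of $F'$ of index prime to $\ell$ vanish. When $a_2=0$, this uses Lemma~\ref{lem:odd} for the form $F'(q)-(F'|T_\ell)(q^\ell)$ of level $M\ell^2$.

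Thus $F'=F(q^\ell)$ for a power series $F$. By Mazur's lemma, $F$ is then a cusp form of weight $2$ on $\Gamma_1(M)$. (This is \cite[Lemma~II.5.9]{Maz}, stated there for $M=1$. The proof uses the $q$-expansion principle and the generation of $\SL_2(\F_\ell)$ by its upper and lower triangular matrices, and it is the same for every $M$.) The form $F$ is fixed by the diamond operators, so $F\in S_2(M,\F)$ by Lemma~\ref{lem:free}(ii). It lies in the generalized eigenspace of $f_M$ for all $T_p$ with $p\neq\ell$. The same then holds for $T_\ell$, whose eigenvalue is determined by $\rb$.

The $n$-th coefficient of $F$ is $\lambda(b_n)$ for $n\in\mathcal N$. So $\lambda\mapsto F$ is injective, and $\dim R\le\dim\T_M^0$.
\end{proof}

We need the following freeness criterion.

\begin{theorem}[{\cite[Thm.~1.1]{Br}}]\label{thm:brochard}
Let $A\to B$ be a local homomorphism of Noetherian local rings with $\edim B\le\edim A$. Then every non-zero finitely generated $B$-module which is flat over $A$ is flat over $B$.
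\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:RT}]
By Lemma~\ref{lem:image} there is a prime $\ell_0\equiv3\bmod4$, not dividing $N$, such that $\rb(\Frob_{\ell_0})$ is non-trivial of odd order. By Proposition~\ref{prop:primes} there is an admissible multiple $M$ of $N\ell_0$ with $H_M^\perp=0$. Lemma~\ref{lem:tangent} gives
\[
 \edim R_M\le\omega(M)-1=\edim\F[\Delta_M].
\]
By Lemma~\ref{lem:free} and Theorem~\ref{thm:brochard}, the quotient $\T_M$ of $R_M$ is flat over $R_M$. Hence $R_M\cong\T_M$, and therefore $R_M^0\cong\T_M^0$. We now remove the prime factors of $M/N$ by Lemma~\ref{lem:descent}, taking $\ell_0$ last.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorems~\ref{thm:main}, \ref{thm:weights} and \ref{thm:algebra}}
Theorem~\ref{thm:algebra} follows from Theorems~\ref{thm:R} and \ref{thm:RT}. Together with Proposition~\ref{prop:D} it gives Theorem~\ref{thm:main}.

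\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Let $w\ge4$ be even. Since $f$ is minimal, every eigenform in $S_w(N)$ congruent to $f$ is a newform. So the corresponding local Hecke algebra over $\OO$ is reduced. These newforms are ordinary at $2$, and the cyclotomic character is trivial modulo $2$. The construction in the proof of Lemma~\ref{lem:surj} therefore gives a surjection from $R_N^0\cong\T$ onto the Hecke algebra of $S_w(N,\F)_f$, which sends $T_n$ to $T_n$. By duality,
\[
 S_w(N,\F)_f\subset S_2(N,\F)_f
\]
as spaces of $q$-series. Equality holds for $w\ge6$, because $E_4\equiv E_6\equiv1\bmod2$.

Let $k\geq3$. By Kohnen's theorem, $\dim\mathcal G'_k=\dim S_{2k}(N,\F)_f=\dim S_2(N,\F)_f$. The operator $T(4)$ is invertible on $\mathcal G'_k$. So by Lemma~\ref{lem:D} the map $D$ embeds $\mathcal G'_k$ in $S_2(N,\F)_f$, and it is a bijection. By (\ref{id:square}), the space $\EE'_k$ is dual to $\T/\mm^{[2]}$. We conclude by Theorem~\ref{thm:algebra}.
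\end{proof}

\subsection{Proof of Theorem~\ref{thm:signs}}\label{ss:signs}
Assume that $f$ is minimal. Let $S$ be the local factor of $S^+_{3/2}(4N,\OO)$ whose reduction is $\mathcal G'_1$. Every eigenform of level $N$ with the relevant residual representation is new, and has $T_p=\pm1$ for $p\mid N$. So by Kohnen's theorem $S$ is already cut out by the $T(p^2)$ with $p\nmid N$. These operators preserve the spaces $S^{+,\epsilon}_{3/2}(4N)$. Hence the projections onto these spaces act on $S\otimes\Q$.

By Lemma~\ref{lem:generators} and Theorem~\ref{thm:RT}, the $T_p$ with $p\nmid2N$ generate $\T$. Proposition~\ref{prop:D} and Nakayama's lemma then show that
\begin{equation}\label{id:span}
 \text{the functionals $c(4n)$ with $(n,2N)=1$ generate $\Hom(S,\OO)$.}
\end{equation}
Each projection either keeps or kills such a coefficient. Therefore the projections preserve $S$. They also preserve $\EE'_1$, which is cut out of $\mathcal G'_1$ by the $T(p^2)$ with $p\nmid2N$.

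Put $A:=\T/\mm^{[2]}$. For $\gamma\in\{\pm1\}^t$, let $A_\gamma$ be the span of the $T_n$ such that $(n,2N)=1$ and $\left(\frac np\right)=\gamma_p$ for all $p\mid N$. We have shown that $A=\bigoplus_\gamma A_\gamma$, and that $A_\gamma$ is dual to $\EE'_1\cap S^{+,\epsilon}_{3/2}(4N,\F)$, where $\epsilon_p=\left(\frac{-1}{p}\right)\gamma_p$. By the Hecke relations this is a grading of the algebra $A$.

Let $\psi$ be a non-trivial character of $\{\pm1\}^t$. We regard it also as a quadratic character of $G_\Q$. It defines a coarser grading $A=A^+\oplus A^-$. We compute
\[
 \delta(\psi):=\sum_\gamma\psi(\gamma)\dim A_\gamma=\dim A^+-\dim A^-.
\]
If $a_p\ne0$ for some $p\nmid2N$ with $\psi(p)=-1$, then $A^-$ contains the unit $T_p$, and $\delta(\psi)=0$.

Otherwise we call $\psi$ exceptional. In that case $\rb(\sigma)^2=1$ whenever $\psi(\sigma)=-1$. Such an element inverts $\rb(\ker\psi)$, which is therefore abelian. So $G$ is dihedral and $\psi$ is its sign character. Complex conjugation and the inertia groups at $p\mid N$ have images of order $2$. Hence
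\[
 \psi=\left(\frac{\cdot}{N}\right)\quad\text{and}\quad\psi(-1)=-1.
\]
Moreover $A^-$ lies in the maximal ideal of $A$, so the generators $x_1,\dots,x_d$ can be chosen homogeneous for the coarser grading. Their squarefree monomials form a basis by Theorem~\ref{thm:algebra}. Consequently $\delta(\psi)=0$ if $A^-\ne0$, and $\delta(\psi)=2^d$ if $A^-=0$.

We show that $A^-=0$ if and only if $s=0$. If $s=0$, then $Z_N$ consists of coboundaries. So the universal representation over $A$ is conjugate to a twist of $\rb$. Then $T_p=0$ in $A$ whenever $\psi(p)=-1$, and hence $A^-=0$.

If $s>0$, Proposition~\ref{prop:lift} gives a point $\rho=(1+\ve c)\rb$ of $\DD_N^0(\F[\ve])$ such that $\pi(c)$ is not a coboundary. Since $W$ is projective and irreducible, $\pi(c(H))$ spans $W$. Let $\sigma$ be a complex conjugation. For $h\in H$ we have $\psi(h\sigma)=-1$ and
\[
 \tr\rho(h\sigma)=\tr\rho(\sigma)+\ve\tr(c(h)\rb(\sigma)).
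\]
This is not constant in $h$, because $\rb(\sigma)$ is a non-scalar element of $\ad^0$. By Chebotarev's theorem some $T_p$ with $\psi(p)=-1$ is non-zero in $A$.

We now apply Fourier inversion on $\{\pm1\}^t$. If $s\ge1$, then $\delta(\psi)=0$ for every non-trivial $\psi$, so $\dim A_\gamma=2^{d-t}=2^{s-1}$. If $s=0$, then $2^{d-t}$ is not an integer, so the exceptional character must exist. Then $\dim A_\gamma=\frac12(1+\prod_p\gamma_p)$. Since $\left(\frac{-1}{N}\right)=-1$ in this case, Theorem~\ref{thm:signs} follows. \qed

\subsection{Elliptic curves and Jacobi forms}\label{ss:jacobi}
\begin{proof}[Proof of Corollary~\ref{cor:semistable}]
The representation $E[2]$ is absolutely irreducible on $G_2$, and complex conjugation acts non-trivially because the discriminant is negative. We have $a_2=0$. At each $p\mid N$ the minimal discriminant has odd valuation, so $E[2]$ is ramified. Thus (H1)--(H3) hold and $f$ is minimal.

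It remains to show that $\Sel(f)=\Sel_2(E/\Q)\otimes\F$. At $2$ the local conditions agree by Lemma~\ref{lem:ss}(i). At an odd prime the geometric component group has odd order, so the Kummer image is the space of unramified classes. Let $p\mid N$. Then $V_p^+=V^{I_p}$, the space $H^1(G_p,V_p^+)$ has dimension $2$, and the kernel of its map to $H^1(G_p,V)$ is spanned by the class of the extension $V$, which is ramified. So its image is also the space of unramified classes. The corollary now follows from Theorem~\ref{thm:main}.
\end{proof}

Let $N$ be an odd prime, and let $L$ be as in Theorem~\ref{thm:jacobi}, with quadratic form $\beta$. The group $L^\sharp/L$ is cyclic of order $2N$. If $x_0$ is a generator, then $\beta(jx_0)\equiv aj^2/4N\bmod\Z$ for some $a$ prime to $2N$. Milgram's formula gives $a\equiv1\bmod4$ and $\left(\frac aN\right)=\epsilon(L)$.

Let $\phi=\sum_xh_x\theta_{L,x}$ be the theta decomposition of $\phi\in J_L$. The weight is even, so $h_{-x}=h_x$. The class of $\beta(x)$ modulo $\Z$ determines $x$ up to sign. Hence we can write
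\[
 h_x=\sum_{n\equiv-4N\beta(x)\bmod4N}C(n)\,q^{n/4N}
\]
with coefficients $C(n)$ independent of $x$. For $p\nmid2N$, the operator $T^J(p)$ acts on the $C(n)$ by formula (\ref{id:hecke}) with $k=1$ (see~\cite{Aj} or \cite[\S2.6]{Ha}). The map
\[
 \iota:\ \phi\longmapsto\frac12\sum_xh_x(4N\tau)=\sum_{N\nmid n}C(n)q^n+\frac12\sum_{N\mid n}C(n)q^n
\]
is an isomorphism of $J_L$ onto $S^{+,\epsilon(L)}_{3/2}(4N)$; see \cite[Thm.~5.6]{EZ} for $r=1$ and \cite[\S5]{Zh} in general. It carries $T^J(p)$ to $T(p^2)$. In particular, (\ref{id:SZ}) follows from~\cite{SZ} for $\epsilon(L)=1$, and then from Kohnen's theorem for $\epsilon(L)=-1$.

\begin{proof}[Proof of Theorem~\ref{thm:jacobi}]
The module $E[2]$ is ramified at $N$. Otherwise the field of a point of order $2$ would be a cubic field, unramified outside $2$ and tame at $2$, which contradicts Minkowski's bound. So the proof of Corollary~\ref{cor:semistable} applies: $f$ is minimal and $2^s=\#\Sel_2(E/\Q)$.

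Every newform of level $N$ with residual representation $E[2]$ is non-ordinary at $2$. Hence the module $S$ of \S\ref{ss:signs} is the localization of $S^+_{3/2}(4N,\OO)$ at the ideal generated by $2$ and the $T(p^2)-a_p(E)$ with $p\nmid2N$. The lattice $\iota(J_L(\Z))$ contains $S^{+,\epsilon(L)}_{3/2}(4N,\Z)$, and its elements have integral coefficients at all indices prime to $N$. By (\ref{id:span}), the two lattices become equal after we tensor with $\OO$ and localize at this ideal. The theorem now follows from Theorem~\ref{thm:signs}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SZ}]
Let $P$ and $P'$ be the $\Z_2$-duals of the localizations of $J_L(\Z_2)$ and $S_2^{-\epsilon(L)}(N,\Z_2)$, respectively. By (\ref{id:SZ}) they have the same annihilator in the algebra generated by the $T_p$ with $p\nmid2N$. Since these operators generate $\T$, the module $P'$ is generated by the first Fourier coefficient. Hence $P\cong P'$ if and only if $P$ is generated by at most one element. By Nakayama's lemma, the minimal number of generators of $P$ is $\mu_L(E)$. By Theorem~\ref{thm:jacobi}, this is at most $1$ exactly when $\dim\Sel_2(E/\Q)\le1$.
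\end{proof}

\end{document}
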